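\documentclass[11pt]{amsart}
\usepackage{amssymb}

\def\FF{{\mathbb F}}
\def\QQ{{\mathbb Q}}
\def\AA{{\mathbb A}}
\def\PP{{\mathbb P}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cW{{\mathcal W}}
\def\htop{h_{\mathrm{top}}}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{example}[subsubsection]{Example}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{subsection}

\begin{document}

\title[Entropy over local fields]{Entropy of analytic maps over non-archimedean local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every analytic self-map of a compact manifold over a non-archimedean local field is asymptotically entropy expansive, in any dimension and any characteristic. The rate is explicit and does not depend on the field. It follows that such a map has a measure of maximal entropy, and that topological entropy is upper semicontinuous in analytic families. We also show that topological entropy is the growth rate of a sequence of non-archimedean integrals, and that it is continuous in dimension one. These are analogues of theorems of Yomdin, Newhouse, Buzzi and Kozlovski. The proofs use neither parametrizations of definable sets nor resolution of singularities.
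\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
A basic principle of smooth dynamics is that a very regular map cannot produce much entropy at very small scales. Over the reals, this is what guarantees measures of maximal entropy when no hyperbolicity is assumed, and what ties entropy to the growth of volumes. We establish the same principle, with the same consequences, for analytic maps over all non-archimedean local fields. In particular, every endomorphism of a projective variety over $\QQ_p$ or $\FF_q((t))$ has a measure of maximal entropy on its set of rational points.

\subsection{}
In \cite{Yom87}, Yomdin bounded the local volume growth of a $C^\infty$ self-map $f$ of a compact real manifold, by means of parametrizations of semi-algebraic sets; see also \cite{Gro87}. Newhouse \cite{New} deduced that entropy is upper semicontinuous and that $f$ has a measure of maximal entropy. Buzzi \cite{Buz} showed that $f$ is asymptotically entropy expansive in the sense of Misiurewicz \cite{Mis}, which means that the entropy hidden below scale $\varepsilon$ tends to zero with $\varepsilon$. For real analytic maps this entropy is $O(\log|\log\varepsilon|/|\log\varepsilon|)$, by work of Yomdin \cite{Yom91} for surfaces and of Burguet, Liao and Yang \cite{BLY} in general. Kozlovski \cite{Koz}, completing an inequality of Przytycki \cite{Prz}, expressed the topological entropy of $f$ by an integral formula.

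For the points of a variety over a local field, the results on entropy that we know of rest on a symbolic model, as for the repellers of \cite{FLWZ} and the H\'enon horseshoes of \cite{ADP}. The entropy of the action on the Berkovich space, studied in \cite{FRL} and \cite{FTX}, is in general larger and does not decide these questions. Non-archimedean Yomdin--Gromov parametrizations were constructed, for diophantine purposes, by Cluckers, Comte and Loeser \cite{CCL} in characteristic zero and by Cluckers, Forey and Loeser \cite{CFL} in large positive characteristic. They suggest a route to the qualitative statements over $p$-adic fields, although we know of no place where it has been followed. This route is closed over $\FF_q((t))$ for fixed $q$, where no tame geometry of definable sets is available (see \cite[Section 2]{Clu}).

\medskip

The paper is organized as follows. Section \ref{sec:count} contains two tools. The first is a bound, of the type proved by Oesterl\'e \cite{Oes}, for the number of residue classes met by a variety. It plays the role that Lelong's inequality has in Gromov's estimate for holomorphic maps \cite{Gro03}. The second turns an approximate solution of a large polynomial system into an exact solution of almost all of its equations.

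Section \ref{sec:tail} contains the main estimate, Theorem \ref{thm:tail}. If $f$ is an analytic map in dimension $d$ whose Taylor coefficients are bounded by $L$, in the sense of Definition \ref{def:bounded}, then the entropy below scale $\varepsilon\le L^{-2}$ is at most
$$
8d\,\log L\cdot\frac{\log (66\,|\log\varepsilon|)}{|\log\varepsilon|},
$$
whatever the local field is. Yomdin's argument proceeds by induction on time at a fixed scale. We treat all times at once and proceed by induction on the scale, passing from $\varepsilon$ to $\varepsilon^2$. Measures of maximal entropy and upper semicontinuity follow in Corollaries \ref{cor:mme} and \ref{cor:usc}. Example \ref{ex:sharp} shows that the rate is optimal up to the factor $\log|\log\varepsilon|$. We do not know whether this factor is needed.

In Section \ref{sec:int} we prove in Theorem \ref{thm:int} that
$$
\htop(f)=\lim_{n\to\infty}\frac1n\log\int_X\max_{0\le i\le d}\big\|{\textstyle\bigwedge^i} Df^n(x)\big\|\,|dx| .
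$$
In Section \ref{sec:one} we show that topological entropy is continuous in dimension one. We do not treat lower semicontinuity in higher dimension.

\section{Residue classes and approximate solutions}\label{sec:count}

\subsection{}
Throughout, $F$ is a non-archimedean local field of any characteristic, with valuation ring $\cO$, uniformizer $\varpi$ and residue field of cardinality $q$. We normalize the absolute value by $|\varpi|=q^{-1}$ and the Haar measure $|dx|$ on $F^d$ by giving measure $1$ to $\cO^d$. The norm of a vector or a matrix is the largest absolute value of its entries. Logarithms are natural.

For a matrix $M$ with $c$ rows and at least $c$ columns, let $\nu(M)$ be the largest absolute value of a $c\times c$ minor, with $\nu(M)=1$ if $c=0$. This is the norm of the exterior product of the rows. Hence $\nu(M)\le\nu(M_1)\nu(M_2)$ when the rows of $M$ are divided between $M_1$ and $M_2$.

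The degree of a closed subvariety of affine space over an algebraic closure $\overline F$ is the sum of the degrees of its irreducible components. We use B\'ezout's inequality $\deg(V\cap V')\le\deg V\cdot\deg V'$, see \cite[Theorem 1]{Hei}.

\subsection{Residue classes met by a variety}
Bounds of the following kind are due to Serre \cite{Ser81} and Oesterl\'e \cite{Oes} for $F=\QQ_p$. We give a proof valid in all characteristics. It is essential for us that the bound does not involve $N$.

\begin{prop}\label{prop:oes}
Let $V\subset\AA^N_{\overline F}$ be a closed subvariety of pure dimension $e$, and let $m\ge1$. Then $V\cap\cO^N$ meets at most $q^{me}\deg V$ cosets of $\varpi^m\cO^N$.
\end{prop}

\begin{proof}
Let $S\subset V\cap\cO^N$ consist of points that are pairwise incongruent modulo $\varpi^m$. Put $P(T)=\prod_a(T-a)$, where $a$ runs over representatives of $\cO/\varpi^m$. For $t\in\cO$, the product of the numbers $|t-a|$ over all $a\not\equiv t$ does not depend on $t$. Hence there is $\rho\in F^\times$ such that, for every $t\in\cO$, the polynomial $\rho^{-1}P(t+\varpi^mZ)$ lies in $\cO[Z]$ and its reduction has degree exactly one.

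Let $F'$ be a finite extension of $F$ over which the components of $V$ are defined, with valuation ring $\cO'$. For $x\in S$ choose a component through $x$, and let $\cW_x$ be its closure in $\operatorname{Spec}\cO'[Z_1,\ldots,Z_N]$, where the original coordinates are $T=x+\varpi^mZ$. The scheme $\cW_x$ is integral and flat over $\cO'$. Its special fiber contains the origin, so it is nonempty and of pure dimension $e$. The reductions of the functions $\rho^{-1}P(T_j)$ are affine coordinates on the ambient space of this fiber. A general affine subspace of codimension $e$ meets an $e$-dimensional variety in a nonempty finite set. Thus, after enlarging $F'$, we can choose $c_{ij}\in\cO'$ such that the polynomials
$$
g_i=c_{i0}+\sum_{j=1}^Nc_{ij}\,\rho^{-1}P(T_j),\qquad 1\le i\le e,
$$
cut out a nonempty finite subset of the special fiber of $\cW_x$, for every $x\in S$.

The local ring of $\cW_x$ at a point of this finite set has dimension $e+1$. Its quotient $A$ by $g_1,\ldots,g_e$ has dimension at least one, while $A/\varpi A$ has dimension zero. So the point lies on a component of $\cW_x\cap\{g_1=\cdots=g_e=0\}$ which is flat of relative dimension zero. The generic point of this component gives an isolated point of the generic fiber. Its coordinates $Z_j$ are integral, since the valuation of $F'$ extends uniquely to finite extensions. In the coordinates $T$, it therefore lies at distance at most $q^{-m}$ from $x$.

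Different $x\in S$ give different points. The $g_i$ have degree at most $q^m$, so by B\'ezout's inequality a component $W$ of $V$ is chosen for at most $q^{me}\deg W$ points $x$. Summing over $W$ finishes the proof.
\end{proof}

\subsection{Discarding equations}
Newton's method cannot be applied to a large system whose Jacobian matrix is badly conditioned. The next lemma says that only a few of the equations can be responsible for this.

\begin{lem}\label{lem:discard}
Let $E=(E_1,\ldots,E_c)$ be polynomials in $N\ge c$ variables over $F$, whose terms of degree at least two have coefficients in $\cO$. Let $w\in\cO^N$ and let $a,R>0$ be real numbers. Suppose that the Jacobian matrix $M=DE(w)$ satisfies $\|M\|\le q^a$ and $\nu(M)\ge1$, and that $|E(w)|<q^{-2R}$. Then there are $I\subset\{1,\ldots,c\}$ and $w'\in\cO^N$ such that
$$
c-\#I\le ca/R,\qquad |w'-w|\le q^R|E(w)|,
$$
and such that $E_I=(E_i)_{i\in I}$ vanishes at $w'$, with $DE_I(w')$ of rank $\#I$.
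\end{lem}

\begin{proof}
Write $M_I$ for the matrix formed by the rows in $I$, and choose $I$ maximizing $\nu(M_I)q^{R\#I}$. Comparison with the full set of rows gives $q^{(a+R)\#I}\ge q^{Rc}$, whence $c-\#I\le ca/R$. Comparison with $I\setminus\{i\}$ gives $\nu(M_{I\setminus\{i\}})\le q^R\nu(M_I)$ for all $i\in I$. By Cramer's rule, applied to a square submatrix realizing $\nu(M_I)$, the matrix $M_I$ has a right inverse $H$ with $\|H\|\le q^R$.

Put $\delta=|E(w)|$ and write $E_I(w+y)=E_I(w)+M_Iy+Q(y)$, where $Q$ has order at least two and coefficients in $\cO$. The map $u\mapsto-E_I(w)-Q(Hu)$ preserves the ball $|u|\le\delta$ and has Lipschitz constant at most $q^{2R}\delta<1$ on it. Let $u$ be its fixed point and put $w'=w+Hu$. Then $E_I(w')=0$, and $DE_I(w')H$ differs from the identity by a matrix of norm less than one.
\end{proof}

\section{Entropy at small scales}\label{sec:tail}

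\subsection{Analytic maps and their cylinders}
An analytic map is one that is locally given by convergent power series. Manifolds have pure dimension $d\ge1$.

\begin{defn}\label{def:bounded}
Let $X\subset F^d$ be a finite union of cosets of $\cO^d$ and let $\ell\ge1$ be an integer. A map $f:X\to X$ is \emph{$\ell$-bounded} if for every $x\in X$ one has
$$
f(x+z)=f(x)+\sum_{|\alpha|\ge1}a_\alpha(x)z^\alpha\qquad(z\in\cO^d),
$$
with $a_\alpha(x)\to0$ as $|\alpha|\to\infty$, and $|a_\alpha(x)|\le L:=q^\ell$ for all $\alpha$.
\end{defn}

\begin{remark}\label{rem:normal}
Every analytic self-map $f$ of a compact $F$-analytic manifold is analytically conjugate to an $\ell$-bounded map for some $\ell$. Indeed, the manifold is a finite disjoint union of balls \cite{Ser65}, so we may view it as a compact open subset of $F^d$. For large $k_0$ it is a union of cosets of $\varpi^{k_0}\cO^d$, on each of which $f$ is given by one convergent power series, and we conjugate by multiplication by $\varpi^{-k_0}$. The same $k_0$ and $\ell$ work for all members of an analytic family with compact parameter manifold.
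\end{remark}

Unless otherwise stated, $f:X\to X$ is from now on $\ell$-bounded, and we write $x_j=f^j(x)$.

\begin{lem}\label{lem:iterate}
For $x\in X$, $n\ge0$ and $|z|\le q^{-\ell n}$ one has
$$
f^n(x+z)=x_n+\sum_{|\alpha|\ge1}b_\alpha z^\alpha,\qquad\text{with } |b_\alpha|\le q^{\ell n|\alpha|}.
$$
\end{lem}

\begin{proof}
By induction on $j\le n$, the map $u\mapsto f^j(x+\varpi^{\ell n}u)-x_j$ is given on $\cO^d$ by a convergent power series with no constant term and with coefficients in $\varpi^{\ell(n-j)}\cO^d$.
\end{proof}

\begin{defn}
Let $n,k\ge0$ be integers. The \emph{$(n,k)$-cylinder} of $x\in X$ is the set of $x'\in X$ such that $|f^j(x')-x_j|\le q^{-k}$ for $0\le j\le n$. These sets form a finite partition of $X$ into open sets, and we write $N(n,k)$ for their number. Let $\cP_k$ be the partition into $(0,k)$-cylinders. For $m\ge k$, let $N(n,m\,|\,k)$ be the largest number of $(n,m)$-cylinders contained in one $(n,k)$-cylinder. The \emph{entropy below scale $q^{-k}$} is
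$$
h^*(f,k)=\sup_{m\ge k}\ \limsup_{n\to\infty}\frac1n\log N(n,m\,|\,k).
$$
The map $f$ is \emph{asymptotically entropy expansive} if $h^*(f,k)\to0$ as $k\to\infty$.
\end{defn}

Thus $h^*(f,k)$ is the conditional entropy of \cite{Mis} relative to $\cP_k$. We use the standard results of ergodic theory freely, see \cite{Wal}. In particular $\htop(f)=\sup_kh(f,\cP_k)$, where
$$
h(f,\cP_k)=\lim_n\frac{\log N(n,k)}{n+1}=\inf_n\frac{\log N(n,k)}{n+1},
$$
and $h_\mu(f)=\sup_kh_\mu(f,\cP_k)$ for every invariant Borel probability measure $\mu$.

\subsection{From one scale to its square}

\begin{prop}\label{prop:double}
For $k\ge2\ell$ and $n\ge0$ one has
$$
N(n,2k\,|\,k)\le q^{dk}\,(33\,k\log q)^{d(1+4\ell n/k)}.
$$
\end{prop}

\begin{proof}
Fix $x\in X$. To a point $x'$ of its $(n,k)$-cylinder attach
$$
y=(y_0,\ldots,y_n)\in\cO^{d(n+1)},\qquad y_j=\varpi^{-k}(f^j(x')-x_j).
$$
We have to count the classes of these vectors modulo $\varpi^k$. Put
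$$
T=\lfloor k/(2\ell)\rfloor,\qquad s=\lfloor n/T\rfloor,\qquad B=\lceil k\log q\rceil,\qquad D=4B+3 .
$$

\emph{Step 1: truncation.} By Lemma \ref{lem:iterate}, for $0\le i\le T$ and $j+i\le n$ we have $y_{j+i}=G_{j,i}(y_j)$. Here $G_{j,i}$ is a power series, independent of $x'$, whose coefficients of degree $r$ have norm at most
$$
q^{\ell Tr-k(r-1)}\le q^{k-kr/2}.
$$
So the linear coefficients have norm at most $q^{k/2}$ and the higher ones are integral. Let $P_{j,i}$ be the part of $G_{j,i}$ of degree at most $D$. On $\cO^d$ it differs from $G_{j,i}$ by at most $q^{-(2B+1)k}$.

Take $N=d(s+1)$ variables $w=(w_0,\ldots,w_s)$ with $w_a\in\AA^d$, and let $E$ be the system of $c=ds$ polynomials
$$
w_{a+1}-P_{aT,T}(w_a),\qquad0\le a<s.
$$
Define $\Phi:\AA^N\to\AA^{d(n+1)}$ by $\Phi(w)_{aT+i}=P_{aT,i}(w_a)$, for $0\le i<T$ and $aT+i\le n$. Since $P_{aT,0}$ is the identity, $\Phi$ is a closed embedding. It has degree at most $D$ and is $q^{k/2}$-Lipschitz on $\cO^N$.

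\emph{Step 2: moving onto a variety.} Let $y$ be attached to $x'$ and put $w=(y_0,y_T,\ldots,y_{sT})$. Both $|E(w)|$ and $|\Phi(w)-y|$ are at most $q^{-(2B+1)k}$. The matrix $DE(w)$ has norm at most $q^{k/2}$, and its minor for the variables $w_1,\ldots,w_s$ equals $1$. Apply Lemma \ref{lem:discard} with the exponents $k/2$ and $R=Bk$. We get a set $I$ with
\begin{equation}\label{eq:I}
c-\#I\le c/(2B)
\end{equation}
and a point $w'\in\cO^N$ with $|w'-w|\le q^{-(B+1)k}$. Since $DE_I(w')$ has full rank, $w'$ lies on the union $V_I$ of the components of $\{E_I=0\}$ of dimension $N-\#I$. Moreover $|\Phi(w')-y|\le q^{-k}$. Hence the class of $y$ modulo $\varpi^k$ meets $\Phi(V_I)$.

\emph{Step 3: counting.} The varieties $V_I$ do not depend on $x'$. By B\'ezout's inequality $\deg V_I\le D^{\#I}$. Pulling back $N-\#I$ general hyperplanes by $\Phi$, we find $\deg\Phi(V_I)\le D^N$. By \eqref{eq:I} the dimension of $V_I$ is at most $d+c/(2B)$. So, by Proposition \ref{prop:oes}, the variety $\Phi(V_I)$ meets at most
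$$
D^Nq^{dk}q^{kc/(2B)}\le D^Nq^{dk}\exp(c/2)
$$
classes. There are at most $2^c$ sets $I$, and $c\le N$. The number of classes of vectors $y$ is therefore at most $q^{dk}(2\exp(1/2)D)^N$. As $k\log q\ge2\log2$, we have $D\le10\,k\log q$, so that $2\exp(1/2)D\le33\,k\log q$. Finally $T\ge k/(4\ell)$, whence $N\le d(1+4\ell n/k)$.
\end{proof}

\subsection{Asymptotic entropy expansiveness}
Put
$$
\eta(k)=\frac{8d\ell\,\log(66\,k\log q)}{k}.
$$
With $\varepsilon=q^{-k}$ and $L=q^\ell$, this is the quantity displayed in the introduction.

\begin{thm}[Entropy at small scales]\label{thm:tail}
Let $k\ge2\ell$, let $n,r\ge0$, and put $m=2^rk$. Then
\begin{equation}\label{eq:tail}
N(n,m\,|\,k)\le q^{d(m-k)}\,(33\,m\log q)^{dr}\exp(\eta(k)n).
\end{equation}
In particular $h^*(f,k)\le\eta(k)$, and every analytic self-map of a compact $F$-analytic manifold is asymptotically entropy expansive.
\end{thm}

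\begin{proof}
Multiply the bounds of Proposition \ref{prop:double} for $k,2k,\ldots,2^{r-1}k$. In the logarithm of the product, the coefficient of $n$ is at most
$$
\frac{4d\ell}{k}\sum_{i\ge0}2^{-i}\big(\log(33\,k\log q)+i\log2\big)=\eta(k).
$$
This gives \eqref{eq:tail}. The other assertions follow, since $N(n,m\,|\,k)$ increases with $m$, and by Remark \ref{rem:normal}.
\end{proof}

The next two corollaries are deduced as in the real case \cite{Mis}, \cite{New}.

\begin{cor}[Measures of maximal entropy]\label{cor:mme}
Let $Y$ be a nonempty compact subset of an $F$-analytic manifold. Let $f$ be an analytic map from a neighborhood of $Y$ to this manifold, with $f(Y)\subset Y$. Then $\mu\mapsto h_\mu(f)$ is upper semicontinuous on the invariant probability measures on $Y$. Hence $f_{|Y}$ has a measure of maximal entropy, and an equilibrium state for every continuous potential.
\end{cor}

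\begin{proof}
Choose a compact open set $X\supset Y$ in the domain of $f$. Redefine $f$ on the compact open set $X\setminus f^{-1}(X)$ to be a constant in $X$. This does not change $f_{|Y}$, so by Remark \ref{rem:normal} we may suppose that $f:X\to X$ is $\ell$-bounded.

For any $\mu$, the entropy of the partition into $(n,m)$-cylinders exceeds that of the partition into $(n,k)$-cylinders by at most $\log N(n,m\,|\,k)$. Theorem \ref{thm:tail} thus gives
$$
h_\mu(f,\cP_k)\le h_\mu(f)\le h_\mu(f,\cP_k)+\eta(k)\qquad(k\ge2\ell).
$$
Cylinders are open and closed, so $h_\mu(f,\cP_k)$ is an infimum of continuous functions of $\mu$. Hence $h_\mu(f)=\inf_k\big(h_\mu(f,\cP_k)+\eta(k)\big)$ is upper semicontinuous. The invariant probability measures on $Y$ form a compact set, and the variational principle gives the last assertion.
\end{proof}

\begin{remark}
The corollary applies to every compact invariant set of a polynomial map of $F^d$, for instance of a H\'enon map. It also applies to $Y=V(F)$, if nonempty, for any endomorphism of a possibly singular projective variety $V\subset\PP^N$. Indeed, the endomorphism extends analytically to $\PP^N(F)$ near each point of $Y$, and these extensions can be patched along a partition into compact open sets.
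\end{remark}

\begin{cor}[Upper semicontinuity]\label{cor:usc}
Topological entropy is upper semicontinuous on the set of $\ell$-bounded self-maps of $X$, for the topology of uniform convergence. In particular it is upper semicontinuous in analytic families.
\end{cor}

\begin{proof}
By Theorem \ref{thm:tail} we have $h(f,\cP_k)\le\htop(f)\le h(f,\cP_k)+\eta(k)$, so that
$$
\htop(f)=\inf_{k\ge2\ell,\ n\ge0}\Big(\frac{\log N(n,k)}{n+1}+\eta(k)\Big).
$$
If $\sup_X|f-g|\le q^{-k-\ell n}$, then $|f^j-g^j|\le q^{-k}$ for $j\le n$, and $f$ and $g$ have the same $(n,k)$-cylinders. So each term of the infimum is locally constant in $f$.
\end{proof}

\begin{example}\label{ex:sharp}
We show that $h^*(f,k)$ can be of order at least $1/k$, over any $F$. Let $X$ be the union of two cosets $X_0$ and $X_1$ of $\cO^2$ in $F^2$, each identified with $\cO^2$ by a translation. Define an analytic map by
$$
(z,a)_1\mapsto(z(z-a),a)_0,\qquad
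(x,a)_0\mapsto\begin{cases}(x/\varpi,a)_0&\text{if }|x|<1,\\(x-1,a)_1&\text{if }|x|=1.\end{cases}
$$
(The normalization of Remark \ref{rem:normal} only shifts $k$ by one.) Fix $k\ge1$. By Hensel's lemma, for each $u'\in\cO$ the equation
$$
u(u-1)=\varpi(1+\varpi^ku')
$$
has one solution $u\equiv0$ and one solution $u\equiv1$ modulo $\varpi$. For either solution, the orbit of $(\varpi^ku,\varpi^k)_1$ visits the points $(\varpi^i(1+\varpi^ku'),\varpi^k)_0$ for $i=2k+1,\ldots,0$, and then reaches $(\varpi^ku',\varpi^k)_1$ at time $2k+3$.

Solve backwards $s$ times and put $n=s(2k+3)$. We obtain $2^s$ points in a single $(n,k)$-cylinder which lie in different $(n,k+1)$-cylinders. Hence
$$
h^*(f,k)\ge\frac{\log2}{2k+3}.
$$
In particular, an analytic map can have positive entropy below every scale.
\end{example}

\section{Entropy and non-archimedean integrals}\label{sec:int}

\subsection{The volume of the space of orbits}
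Let $L_n(x)$ be the Jacobian matrix of $\gamma_n:x\mapsto(x_0,\ldots,x_n)$. It consists of the blocks $\mathrm{Id},Df(x),\ldots,Df^n(x)$, one above the other. Let $J_n(x)$ be the largest absolute value of its $d\times d$ minors, and put
$$
K_n(x)=\max_{0\le i\le d}\big\|{\textstyle\bigwedge^i} Df^n(x)\big\| .
$$
For $n\ge1$, this is the largest absolute value of a $d\times d$ minor of $L_n(x)$ involving only the first and the last block. Thus
$$
1\le K_n\le J_n,\qquad K_1\le q^{d\ell},\qquad K_{n+n'}(x)\le K_n(x)K_{n'}(x_n).
$$
The integral of $J_n$ over $X$ is the volume of the submanifold $\gamma_n(X)$ for the canonical measure of \cite{Ser81} and \cite{Oes}. It is related to cylinders as follows.

\begin{lem}\label{lem:vol}
If $m>2\ell n$, then $\int_ZJ_n\,|dx|=q^{-dm}$ for every $(n,m)$-cylinder $Z$.
\end{lem}

\begin{proof}
Let $x\in Z$ and $0<|z|\le q^{-m}$. By Lemma \ref{lem:iterate},
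$$
|\gamma_n(x+z)-\gamma_n(x)-L_n(x)z|\le q^{2\ell n}|z|^2<|z|\le|L_n(x)z| .
$$
So $Z=\{x+z: |L_n(x)z|\le q^{-m}\}$, a set of measure $q^{-dm}/J_n(x)$. The same lemma gives $\|L_n(x+z)-L_n(x)\|<1$. Since $L_n(x)$ has a left inverse of norm one, $L_n(x+z)=(\mathrm{Id}+C)L_n(x)$ with $\|C\|<1$. Hence $J_n$ is constant on $Z$.
\end{proof}

\subsection{Typical orbits}
We next show that along a typical orbit the manifold $\gamma_n(X)$ is nearly linear on a ball that is not exponentially small.

For $n\ge1$ let $M_n(x)$ be the $dn\times d(n+1)$ matrix of the linear map
$$
(y_0,\ldots,y_n)\mapsto\big(y_{j+1}-Df(x_j)y_j\big)_{0\le j<n}.
$$
Its last $dn$ columns form a unipotent matrix $U$. We have $U^{-1}M_n(x)=(-L'\mid\mathrm{Id})$, where $L'$ is $L_n(x)$ without its first block. So the maximal minors of $M_n(x)$ are, up to sign, the complementary $d\times d$ minors of $L_n(x)$. In particular $\nu(M_n(x))=J_n(x)$.

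\begin{defn}
Let $R_n(x)$ be the least real number $R\ge0$ such that $J_n(x)$ and the absolute values of all minors of size $dn-1$ of $M_n(x)$ are at most $q^RK_n(x)$.
\end{defn}

\begin{lem}\label{lem:local}
Let $k>2R_n(x)+\ell$ be an integer and let $Z$ be the $(n,k)$-cylinder of $x$. Then $K_n$ is constant on $Z$, and $\int_ZK_n\,|dx|\ge q^{-R_n(x)-dk}$.
\end{lem}

\begin{proof}
Put $R=R_n(x)$ and $M=M_n(x)$. Reorder the columns so that $M=(M'\mid M'')$, with $M''$ square and $|\det M''|=J_n(x)$. By Cramer's rule, $A=M''^{-1}M$ has entries in $\cO$ and $\|M''^{-1}\|\le q^R$.

For $x'\in Z$ we have $\|M_n(x')-M\|\le q^{\ell-k}$. So $M_n(x')=M''(A+C)$ with $\|C\|<q^{-R}$. The maximal minors of $M_n(x')$ therefore differ from those of $M$ by less than $q^{-R}J_n(x)\le K_n(x)$. Hence $K_n$ and $J_n$ are constant on $Z$, and it remains to show that $\int_ZJ_n\,|dx|\ge q^{-dk}$.

Under $y_j=f^j(x')-x_j$, the points of $Z$ correspond to the solutions $y\in\varpi^k\cO^{d(n+1)}$ of an equation $My=Q(y)$. Here $Q$ is a power series of order at least two, with coefficients of norm at most $q^\ell$. Splitting $y=(y',y'')$ like the columns of $M$, the equation reads
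$$
y''=-M''^{-1}M'y'+M''^{-1}Q(y',y'').
$$
For each $y'\in\varpi^k\cO^d$ the right side is a contraction of $\varpi^k\cO^{dn}$, so there is a solution $y''$. Thus $Z$ contains at least $q^{d(m-k)}$ distinct $(n,m)$-cylinders for every $m\ge k$. We conclude by Lemma \ref{lem:vol}, taking $m$ large.
\end{proof}

For an ergodic invariant probability measure $\mu$, Kingman's theorem gives $\frac1n\log K_n(x)\to\chi(\mu)$ almost everywhere, where $\chi(\mu)=\inf_T\frac1T\int\log K_T\,d\mu$.

\begin{lem}\label{lem:typical}
If $\mu$ is ergodic, then $R_n(x)=o(n)$ for $\mu$-almost every $x$.
\end{lem}

\begin{proof}
Fix $T\ge1$ and an interval $[a,b]\subset[0,n]$ with integer endpoints. Cut it at the integers of a given class modulo $T$, apply submultiplicativity, and average over the $T$ classes. As $\log K_T\ge0$, we get
$$
\log K_{b-a}(x_a)\le\frac1T\sum_{a\le i<b}\log K_T(x_i)+2Td\ell\log q .
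$$
Now apply Birkhoff's theorem and let $T$ vary. For almost every $x$ we obtain
\begin{equation}\label{eq:pieces}
\sum_i\log K_{b_i-a_i}(x_{a_i})\le n\chi(\mu)+o(n),
\end{equation}
uniformly over all families of at most $2d$ intervals $[a_i,b_i]\subset[0,n]$ with disjoint interiors.

A $d\times d$ minor of $L_n(x)$ is the exterior product of the pull-backs of coordinate forms by $Df^{t_1}(x),\ldots,Df^{t_d}(x)$, for some times $0=t_0\le t_1\le\cdots\le t_d\le n$. Form this product starting at time $t_d$, pulling back from $t_i$ to $t_{i-1}$ at each step. We see that its absolute value is at most $\prod_iK_{t_i-t_{i-1}}(x_{t_{i-1}})$.

A minor of size $dn-1$ of $M_n(x)$ omits one row, say in the block of index $j$. By the submultiplicativity of $\nu$, its absolute value is at most $q^{d\ell}J_j(x)J_{n-j-1}(x_{j+1})$. By the previous paragraph and \eqref{eq:pieces}, these numbers and $J_n(x)$ are all at most $\exp(n\chi(\mu)+o(n))$. Since $K_n(x)=\exp(n\chi(\mu)+o(n))$, the lemma follows.
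\end{proof}

\subsection{The integral formula}

\begin{thm}[Entropy and volume growth]\label{thm:int}
One has
$$
\htop(f)=\lim_{n\to\infty}\frac1n\log\int_XK_n\,|dx|=\lim_{n\to\infty}\frac1n\log\int_XJ_n\,|dx| .
$$
Moreover, $h_\mu(f)\le\chi(\mu)$ for every ergodic $\mu$.
\end{thm}

The last assertion is the analogue of Ruelle's inequality \cite{Rue}. A change of continuous norm on the tangent bundle, or of analytic volume form, changes $\int_XK_n\,|dx|$ by a factor bounded independently of $n$. So, by Remark \ref{rem:normal}, the first equality holds for every analytic self-map of a compact $F$-analytic manifold.

\begin{proof}[Proof of Theorem \ref{thm:int}]
Fix $k\ge2\ell$. Given $n$, let $r\ge0$ be minimal with $m=2^rk>2\ell n$, so that $r=O(\log n)$. By Lemma \ref{lem:vol} and \eqref{eq:tail},
$$
\int_XK_n\,|dx|\le\int_XJ_n\,|dx|=q^{-dm}N(n,m)\le N(n,k)\exp\big(\eta(k)n+O(\log^2n)\big).
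$$
Both upper limits are thus at most $\htop(f)+\eta(k)$, and we let $k\to\infty$.

For the lower bound, fix an ergodic $\mu$, an integer $k$ and $\delta>0$, and put $h=h_\mu(f,\cP_k)$. We use Lemma \ref{lem:typical} and the theorems of Kingman and of Shannon--McMillan--Breiman. They give a set $Y$ with $\mu(Y)\ge1/2$ such that, for all large $n$ and all $x\in Y$,
$$
R_n(x)\le\delta n,\qquad K_n(x)\le\exp(n(\chi(\mu)+\delta)),
$$
and the $(n,k)$-cylinder of $x$ has $\mu$-measure at most $\exp(-n(h-\delta))$. So $Y$ meets at least $\frac12\exp(n(h-\delta))$ of the $(n,k)$-cylinders. Choose a point of $Y$ in each of them.

Let $k'=\lceil3\delta n\rceil$ and let $W$ be the union of the $(n,k')$-cylinders of the chosen points. For large $n$ we have $k'\ge k$ and $k'>2\delta n+\ell$. These cylinders are then disjoint, and Lemma \ref{lem:local} gives
$$
\int_WK_n\,|dx|\ge\tfrac12\exp(n(h-\delta))\,q^{-\delta n-dk'} .
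$$
Letting $n\to\infty$ and then $\delta\to0$, we get $\liminf\frac1n\log\int_XK_n\,|dx|\ge h$. By Lemma \ref{lem:local} we also have $K_n\le\exp(n(\chi(\mu)+\delta))$ on $W$, so the same inequality gives $\chi(\mu)\ge h$. Now let $k\to\infty$, and take the supremum over ergodic $\mu$ using the variational principle.
\end{proof}

\section{Continuity in dimension one}\label{sec:one}

\subsection{}
When $d=1$, the missing half of continuity comes from the horseshoe argument of Katok \cite{Kat}, which takes a simple form in the ultrametric setting.

\begin{thm}
If $d=1$, topological entropy is continuous on the set of $\ell$-bounded self-maps of $X$. In particular, the entropy of a rational map of given degree, acting on $\PP^1(F)$, depends continuously on the map.
\end{thm}

\begin{proof}
Let $\mu$ be ergodic for $f$ with $h=h_\mu(f,\cP_{k_0})>0$ for some $k_0\ge 0$, and let $\delta>0$. By Corollary \ref{cor:usc} and the variational principle, it suffices to show that $\htop(g)\ge h-\delta$ for all $\ell$-bounded $g$ close to $f$.

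Put $\lambda=\int\log|f'|\,d\mu\in[-\infty,\infty)$. Then $\chi(\mu)=\max(0,\lambda)$, so $\lambda>0$ by Theorem \ref{thm:int}, and $\log|f'|$ is integrable. Let $(\hat f,\hat\mu)$ be the natural extension, whose points are two-sided orbits $(x_j)$. Almost surely, as $i\to\infty$,
$$
\tfrac1i\log|(f^i)'(x_{-i})|\to\lambda,\qquad\tfrac1i\log|f'(x_{-i})|\to0 .
$$
Hence there are $k\ge k_0$, an integer $i_0$, a ball $B$ of radius $q^{-k}$ and a set $Y$ with $\hat\mu(Y)>0$ on which the following hold: $x_0\in B$, one has $|(f^i)'(x_{-i})|\ge1$ for $i\ge i_0$, and
$$
\frac{q^{-k}}{|(f^i)'(x_{-i})|}<\min\big(q^{-k_0},\,q^{-\ell}|f'(x_{-i})|\big)\qquad\text{for all } i\ge1 .
$$
By ergodicity, $\hat\mu(Y\cap\hat f^{-n}Y)\ge\hat\mu(Y)^2/2$ for infinitely many $n$. Fix a large such $n$. By the Shannon--McMillan--Breiman theorem, there are $P\ge\exp(n(h-\delta))$ points $x\in B$, lying in different $(n,k_0)$-cylinders, such that $x_n\in B$ and such that the numbers $r_j=q^{-k}/|(f^{n-j})'(x_j)|$ satisfy
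\begin{equation}\label{eq:good}
r_0\le q^{-k},\qquad r_j<\min\big(q^{-k_0},\,q^{-\ell}|f'(x_j)|\big)\quad(0\le j<n).
\end{equation}

For $\ell$-bounded $g$ and $0<|z|\le1$, Taylor's formula gives
$$
\sup_X|g'-f'|\le\max\big(|z|^{-1}\sup_X|g-f|,\ q^\ell|z|\big).
$$
So if $g$ is close enough to $f$, it has the same $(n,k_0)$-cylinders, and each of the $P$ points satisfies $g^n(x)\in B$ and \eqref{eq:good} for $g$, with the same $r_j$.

By Hensel's lemma, $g$ then maps the ball of radius $r_j$ around $g^j(x)$ onto the ball of radius $r_{j+1}$ around $g^{j+1}(x)$. We obtain $P$ balls in $B$, lying in different $(n,k_0)$-cylinders, each of which is mapped onto $B$ by $g^n$. Every finite sequence of these balls is followed by an orbit of $g^n$. Hence $\htop(g)\ge\frac1n\log P\ge h-\delta$.
\end{proof}

\end{document}
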